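\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\hs}{\mathfrak h}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
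\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\lk}{lk}

\title{Profinite rigidity in cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a cubulated hyperbolic group whose boundary is connected and has no local cut points. We prove that $\Gamma$ is profinitely rigid among all cubulated hyperbolic groups, and that $\Out(\wh\Gamma)\cong\Out(\Gamma)$. More generally, every finitely generated residually finite group with profinite completion $\wh\Gamma$ is conjugate, inside $\wh\Gamma$, to a subgroup of $\Gamma$. The results apply to cubulated closed hyperbolic manifolds of every dimension at least three, and to random groups at density less than $1/6$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The profinite completion $\wh\Gamma$ of a finitely generated group $\Gamma$ records its finite quotients, and one would like to know when it determines $\Gamma$.

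\begin{definition}
The group $\Gamma$ is \emph{profinitely rigid} among a class of groups if every member $\Delta$ of the class with $\wh\Delta\cong\wh\Gamma$ is isomorphic to $\Gamma$. It is \emph{absolutely profinitely rigid} if this holds for the class of finitely generated residually finite groups.
\end{definition}

Xu \cite{Xu} recently proved that lattices in $\PSL_2(\C)$ are profinitely rigid among themselves, and that their profinite completions have no new outer automorphisms. His proof uses fibrations and pseudo-Anosov flows. We show that, for cocompact lattices, these conclusions are instances of a theorem that has nothing to do with dimension three.

\begin{definition}
A hyperbolic group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. It is \emph{rigid} if it is non-elementary and no finite-index subgroup splits over a virtually cyclic (possibly finite) subgroup.
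\end{definition}

By Bowditch \cite{Bow}, a hyperbolic group is rigid exactly when its boundary is non-empty, connected and without local cut points. Torsion is allowed throughout.

\begin{mainthm}\label{A}
Every rigid cubulated hyperbolic group is profinitely rigid among all cubulated hyperbolic groups.
\end{mainthm}

Theorem \ref{A} applies to the following groups.
\begin{itemize}[leftmargin=*]
\item Cubulated uniform lattices in $\mathrm{Isom}(\mathbb H^n)$, $n\ge3$. These include all uniform lattices when $n=3$ \cite{BW}, and the standard arithmetic ones for every $n$ \cite{BHW}.
\item Random groups at density less than $1/6$, with overwhelming probability \cite{OW,DGP}.
\item Finitely presented $C'(1/6)$ groups whose boundary is a Menger curve or a Sierpi\'nski carpet \cite{Wis04}.
\end{itemize}

Previously, Liu \cite{Liu} showed that the profinite completion determines a lattice in $\PSL_2(\C)$ among such lattices up to finite ambiguity, and Hanany \cite{Han} determined how profinite isomorphisms act on their homology. Hou \cite{Hou} gave another proof of Xu's theorem. He also proved, in all dimensions, that an equivariant isomorphism between completed cell complexes is induced by a discrete one, but produced such isomorphisms only in dimensions two and three. Bridson, McReynolds, Reid and Spitler \cite{BMRS} found the first absolutely profinitely rigid Kleinian groups. For cubulated hyperbolic groups in general, Wilton and Zalesskii \cite{WZ} began the study of the subgroups of the completion. Jaikin-Zapirain, Souza and Zalesskii \cite{JSZ} detected free splittings for a class of graphs of virtually free groups.

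As in \cite{Xu}, we identify the isomorphisms as well as the groups. An isomorphism $\wh\Delta\to\wh\Gamma$ is \emph{genuine} if it is the completion of an isomorphism $\Delta\to\Gamma$, followed by an inner automorphism of $\wh\Gamma$.

\begin{mainthm}\label{B}
Let $\Gamma$ and $\Delta$ be cubulated hyperbolic groups, with $\Gamma$ rigid. Every isomorphism $\wh\Delta\to\wh\Gamma$ is genuine, and the natural map $\Out(\Gamma)\to\Out(\wh\Gamma)$ is an isomorphism.
\end{mainthm}

Neither hypothesis on $\Gamma$ can be omitted. The cocompact complex hyperbolic lattices of Stover \cite{Sto} are rigid hyperbolic groups that are not determined by their completions. A closed hyperbolic surface group is cubulated, but its outer automorphism group is countably infinite, so it is not isomorphic to the profinite group $\Out(\wh\Gamma)$. We do not treat groups with cyclic splittings or non-uniform lattices.

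Both theorems follow from a statement in which $\Delta$ is arbitrary.

\begin{mainthm}\label{C}
Let $\Gamma$ be a rigid cubulated hyperbolic group, and let $\Delta$ be a finitely generated residually finite group. For every isomorphism $\Phi\colon\wh\Delta\to\wh\Gamma$ there is $g\in\wh\Gamma$ with $g\Phi(\Delta)g^{-1}\le\Gamma$.
\end{mainthm}

Small cancellation groups can have proper finitely generated subgroups with the same completion \cite{Bri}. Theorem \ref{C} says that such subgroups are the only possible obstruction to the absolute rigidity of $\Gamma$. A group is \emph{LERF} if all its finitely generated subgroups are separable, and then no such subgroup exists.

\begin{maincor}\label{D}
A rigid cubulated hyperbolic group that is LERF is absolutely profinitely rigid.
\end{maincor}

The LERF hypothesis holds for locally quasiconvex groups \cite{HW} and for uniform lattices in $\PSL_2(\C)$ \cite{Ago}. So Corollary \ref{D} includes the cocompact case of the conjecture of Bridson and Reid recalled in \cite{Xu}.

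\subsection{Ingredients of the proof}
Regard $\Gamma$ and $\Delta$ as dense subgroups of one profinite group.

\subsubsection{Cup products}
Finite quotients see cup products, so we first need many of them. In a one-ended hyperbolic group every $1$-cycle bounds a locally finite $2$-chain. When the group is cubulated, we show that this chain can be taken periodic (Theorem \ref{transfer}). The proof is an induction along a hierarchy, ending with a matching argument in the spirit of Agol's gluing construction \cite{Ago}.

\subsubsection{Kernels}
Sparse families of hyperplanes give epimorphisms from finite-index subgroups of $\Gamma$ to free groups. The cup products make mod $\ell$ Betti numbers grow unusually fast along the corresponding towers. By an approximation theorem, this growth depends only on the kernel of the tower in $\Delta$. It follows that $\Delta$ meets each closed kernel densely (Theorem \ref{kernel}). Betti number approximation was used for profinite rigidity in \cite{BCR}.

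\subsubsection{Integrality}
We then show that the corresponding quotients of $\Delta$ are free (Proposition \ref{free}). This adapts the method of \cite{BMRS}: an isolated representation is integral at every prime. Here the representation is isolated by a cohomological condition.

\subsubsection{Trees}
Thus $\Delta$ acts on a sequence of trees. The limiting argument of Bestvina and Paulin \cite{Pau} shows that it moves a vertex of each profinite hyperplane tree a finite distance. A Helly argument in a right-angled Artin group then conjugates $\Delta$ into $\Gamma$.

\subsection{Organization of the paper}
Section \ref{s:pre} collects known results. Sections \ref{s:per} and \ref{s:cup} construct the cup products. Sections \ref{s:ker} and \ref{s:int} transfer free quotients from $\Gamma$ to $\Delta$. Sections \ref{s:tree} and \ref{s:real} prove Theorem \ref{C} when $\Delta$ has no virtual cyclic splittings, and Section \ref{s:end} removes this assumption.

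\section{Preliminaries}\label{s:pre}

\subsection{Cube complexes}
Let $X$ be a CAT(0) cube complex with a proper cocompact action of a hyperbolic group. We identify convex subcomplexes with their vertex sets and use the edge-path metric. Distances to a hyperplane are measured to its carrier. For convex $Q$, let $g_Q\colon X\to Q$ be the gate map, that is, nearest point projection. Let $Q^r$ be the convex hull of the $r$-neighbourhood of $Q$; it lies within $r\dim X$ of $Q$. We use two standard facts.
\begin{enumerate}[label=(G\arabic*),leftmargin=*]
\item The map $g_Q$ is $1$-Lipschitz and is constant on every geodesic $[v,g_Qv]$. The gate $g_Qv$ lies on a geodesic from $v$ to any given point of $Q$. If $Q'$ is convex, each point of $g_Q(Q')$ is at distance $d(Q,Q')$ from $Q'$.
\item There is $K=K(X)$ such that if $d(g_Qu,g_Qv)>K$, then every geodesic $[u,v]$ passes within $K$ of $g_Qu$ and of $g_Qv$. In particular, $\operatorname{diam}g_Q(Q')\le K$ when $d(Q,Q')>K$.
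\end{enumerate}

\begin{theorem}\label{known}
Let $\Gamma$ be a hyperbolic group acting properly and cocompactly on $X$.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item \cite{Ago,HW,Hag} Some finite-index subgroup of $\Gamma$ acts freely with special quotient. Quasiconvex subgroups are separable and act cocompactly on convex subcomplexes. Hence, given $R$, there is a finite-index subgroup such that distinct hyperplanes in one orbit are more than $R$ apart.
\item \cite[\S3]{WZ} If $\Gamma$ is torsion-free, the closures in $\wh\Gamma$ of a finite malnormal family of quasiconvex subgroups form a malnormal family.
\item \cite{Min06,Min12} Products of two quasiconvex subgroups are separable. If the action is free and special, then $\Gamma$ is conjugacy separable and $C_{\wh\Gamma}(x)=\ol{C_\Gamma(x)}$ for $x\in\Gamma$.
\item \cite{Wis21,AGM} Suppose $\Gamma$ is torsion-free, $\{H_i\}$ is a finite malnormal family of quasiconvex subgroups, and a quasiconvex subgroup $\Pi$ meets all their conjugates trivially. Then there are finite-index normal subgroups $H_i'\unlhd H_i$ such that $\Gamma/\langle\!\langle\bigcup H_i'\rangle\!\rangle$ is a cubulated hyperbolic group in which $\Pi$ embeds as a quasiconvex subgroup.
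\end{enumerate}
\end{theorem}

The following is a variant of Xu's computation of $N_{\wh\Gamma}(\Gamma)$ in \cite{Xu}.

\begin{lemma}\label{conj}
Let $\Gamma_0\unlhd\Gamma$ be a finite-index subgroup acting freely and specially. If $g\in\wh\Gamma$ conjugates a non-cyclic subgroup of $\Gamma_0$ into $\Gamma$, then $g\in\Gamma$.
\end{lemma}
\begin{proof}
After multiplying on the left by an element of $\Gamma$, assume $g\in\wh\Gamma_0$. Take non-commuting $x,y$ in the subgroup, with centralizers $C_x,C_y$ in $\Gamma_0$. By Theorem \ref{known}(3), $g=\gamma c=\gamma'd$ with $\gamma,\gamma'\in\Gamma_0$, $c\in\ol{C_x}$ and $d\in\ol{C_y}$. Moreover $cd^{-1}=c_0d_0^{-1}$ for some $c_0\in C_x$ and $d_0\in C_y$. Then $c_0^{-1}c\in\ol{C_x}\cap\ol{C_y}$, which is trivial by Theorem \ref{known}(2). So $g=\gamma c_0$.
\end{proof}

\subsection{Profinite trees}
We use the following facts from \cite[Chapters 2, 4 and 6]{Rib}. Two vertices of a profinite tree lie in a smallest subtree $[v,w]$. A finite group acting on a profinite tree fixes a vertex. A non-empty fixed set is a subtree. Every invariant subtree contains a minimal one, and a minimal invariant subtree with more than one point is the only minimal one. Our trees have closed edge sets, so each vertex of a subtree with more than one point lies on an edge of that subtree.

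A \emph{component} of a profinite tree means a connected component of the underlying abstract graph. It is an ordinary tree.

\section{Periodic points}\label{s:per}

Fix a prime $\ell$. The goal of this section is the following theorem.

\begin{theorem}\label{transfer}
Let $P$ be a torsion-free one-ended cubulated hyperbolic group, and let $0\ne a\in H^1(P;\F_\ell)$. Then $P$ has a finite-index subgroup from which $a$ is not a corestriction.
\end{theorem}

\subsection{Systems}
In this subsection, a hyperbolic group $P$ acts freely, cocompactly and specially on $X$, and distinct hyperplanes in one $P$-orbit are more than $K$ apart.

\begin{definition}
Let $L\le P$ act cocompactly on a convex set $C\subseteq X$. Let $(E_v)_{v\in X}$ be an $L$-equivariant family of finite-dimensional $\F_\ell$-vector spaces. An \emph{$(L,C)$-system} is a closed invariant subspace $\cX\subseteq\prod_vE_v$, together with a constant $R$ and linear maps $\pi_Q\colon\cX\to\cX$, one for each convex $Q$ meeting $C$, such that:
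\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\pi_{hQ}=h\pi_Qh^{-1}$ for $h\in L$;
\item $\pi_Qx=x$ on $Q$;
\item $(\pi_Qx)(v)$ depends only on the restriction of $x$ to the ball $B(g_Qv,R)$.
\end{enumerate}
A point of $\cX$ is \emph{periodic} if its $L$-orbit is finite.
\end{definition}

An $(L,C)$-system is also an $(L',C')$-system whenever $L'\le L$ acts cocompactly on a convex set $C'\subseteq C$.

\begin{proposition}\label{periodic}
Periodic points are dense in every $(L,C)$-system.
\end{proposition}

\begin{proof}
We induct on the number of $P$-orbits of hyperplanes crossing $C$. If there are none, then $C$ is a point and $L$ is trivial. Otherwise, let $\cH$ consist of the hyperplanes in one orbit that cross $C$, and let $T$ be the dual tree. Each vertex $t$ of $T$ corresponds to a convex region $X_t$. The induction hypothesis applies to each stabilizer $L_t$ acting on $C\cap X_t$. It also applies to each stabilizer $L_H$, $H\in\cH$, acting on the intersection of $C$ with one side of the carrier of $H$.

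Fix $x_0\in\cX$ and a finite set $\Omega\subseteq X$. We must find a periodic point equal to $x_0$ on $\Omega$.

\smallskip\noindent\emph{Step 1: boundary conditions.}
Choose $H_0\in\cH$, a vertex $o\in C$ of its carrier, and $r\ge R$ such that $\Omega$ is within $r$ of $H_0$. For $H\in\cH$ put
\[
N_H=H^r,\qquad M_H=(N_H)^R,\qquad p_H=g_{M_H}.
\]
By (G2), there is $K_1$ with $\operatorname{diam}p_H(M_{H'})\le K_1$ whenever $H\ne H'$. Put $K_2=K_1+2K$, and choose $\rho\ge K_2+R$ with $\Omega\subseteq B(o,\rho)$.

The group $L_H$ acts cocompactly on $C\cap M_H$. So by induction there is an equivariant family of finite subspaces $\cY_H\subseteq\cX$ such that $\cY_H$ and $\cX$ have the same restriction to $B(w,\rho)$ for each $w\in C\cap M_H$. Choose an equivariant family of linear maps $\sigma_{H,w}\colon\cX\to\cY_H$ such that $\sigma_{H,w}x$ depends only on $x|_{B(w,\rho)}$ and agrees with $x$ there.

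Let $\cX'$ be the space of tuples $(x,(y_H,u_H)_{H\in\cH})$ with $x\in\cX$, $y_H\in\cY_H$ and $u_H\in\cX|_{M_H}$, such that
\begin{equation}\label{constraint}
x-y_H=u_H-\pi_{N_H}u_H\quad\text{on }M_H.
\end{equation}
Here $\pi_{N_H}u_H\in\cX$ is well defined by (iii). Equation \eqref{constraint} implies $x=y_H$ on $N_H$. We always extend $u_H$ to the element $x-y_H+\pi_{N_H}u_H$ of $\cX$.

The \emph{record} of a tuple at $v$ consists of $x(v)$ and the pairs $(y_H,u_H(v))$ for the finitely many $H$ with $v\in M_H$. This identifies $\cX'$ with a closed invariant subspace of a product of finite-dimensional spaces.

\smallskip\noindent\emph{Step 2: corrections far from a convex set.}
Let $Q$ be convex and meet $C$. Call $H$ \emph{near} if $d(M_H,Q)\le K$, and \emph{far} otherwise. For far $H$, the set $p_H(Q)$ has diameter at most $K$, so the pair $(Q,H)$ has trivial stabilizer. We may therefore choose $o_H\in p_H(Q\cap C)\subseteq M_H\cap C$ equivariantly in $(Q,H)$. Then
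\begin{equation}\label{proj}
p_H(Q)\cup p_H(M_{H'})\subseteq B(o_H,K_2)\quad\text{if }H'\ne H\text{ and }d(M_{H'},Q)\le d(M_H,Q).
\end{equation}
Indeed, let $[q,w]$ be a shortest segment from $Q$ to $M_{H'}$. If $d(p_Hq,p_Hw)>K$, the segment passes within $K$ of $p_Hw$. Its length is then at least $d(q,p_Hq)+d(p_Hq,p_Hw)-K>d(Q,M_H)$, which is false. So $d(p_Hq,p_Hw)\le K$, and \eqref{proj} follows.

To \emph{correct} $x\in\cX$ at a far $H$, put $y_H=\sigma_{H,o_H}x$ and add $\pi_{M_H}(y_H-x)$ to $x$. The result equals $y_H$ on $M_H$. By (iii), the added term vanishes at $v$ whenever $p_Hv\in B(o_H,K_2)$. So by (G2):
\begin{itemize}[leftmargin=*]
\item[$(*)$] If the correction at $H$ affects $v$, then $[v,g_Qv]$ passes within $K$ of $p_Hv$ and within $2K$ of $o_H$.
\end{itemize}

Perform these corrections in rounds, in order of increasing $d(M_H,Q)$, and simultaneously within each round. By $(*)$, each vertex is affected finitely many times, so the process converges in $\cX$. By \eqref{proj}, it changes nothing on $Q$ or on the sets $M_H$ with $H$ near. The limit equals $y_H$ on $M_H$ for every far $H$, so \eqref{constraint} holds for these $H$ with $u_H=0$.

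When $Q=\{o\}$, the same process works with every $H$ treated as far. Applied to $x_0$, it gives an element of $\cX'$ whose label $y_{H_0}$ agrees with $x_0$ on $\Omega$. Call this label $y^*$.

\smallskip\noindent\emph{Step 3: $\cX'$ is an $(L,C)$-system.}
Fix $Q$ and a tuple $(x,(y_H,u_H))\in\cX'$. Write $\pi^*=\pi_{Q^D}$, where $D$ is a large constant. For near $H$, put
\[
\varepsilon_H=y_H+\pi^*u_H-\pi_{N_H}\pi^*u_H-\pi^*x\in\cX.
\]
This vanishes at every $v\in Q^D$ with $B(g_{N_H}v,R)\subseteq Q^D$. By (G1), $p_H(Q)$ is within $K$ of $Q$. So we can choose $D$, independently of $Q$ and $H$, such that $\varepsilon_H$ vanishes on the $(K_2+R)$-neighbourhood of $p_H(Q)$.

It follows that $\pi_{M_H}\varepsilon_H$ vanishes on $Q$ and on $M_{H'}$ for every other near $H'$. If it is non-zero at $v$, then $[v,g_Qv]$ passes within $K$ of $p_Hv$. Hence the sum
\[
x''=\pi^*x+\sum_{H\text{ near}}\pi_{M_H}\varepsilon_H
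\]
is locally finite. It satisfies \eqref{constraint} for each near $H$, with the pair $(y_H,\pi^*u_H|_{M_H})$. Now apply Step 2 to $x''$. The result is a tuple in $\cX'$, and this defines $\pi'_Q$. The map $\pi'_Q$ is linear and equivariant, and it preserves the records on $Q$.

It remains to check (iii). Say that a quantity is \emph{determined near} $q$ if it depends only on the original records in a ball about $q$ of uniformly bounded radius. The value $\pi^*x(v)$ is determined near $g_Qv$.

Let $H$ be near, and suppose that $v\in M_H$ or that $\pi_{M_H}\varepsilon_H$ can affect $v$. Put $w=p_Hv$. Then $g_Qw$ is within $K$ of both $g_Qv$ and $M_H$. So $y_H$, and the values of $x$ and $u_H$ close to $g_Qw$, are determined near $g_Qv$. These determine $\varepsilon_H$ and $\pi^*u_H$ close to $w$. Thus $x''(v)$ and the near labels at $v$ are determined near $g_Qv$.

Let $H$ be far. Its label and its correction depend on the values, just before its round, on the $\rho$-neighbourhood of $M_H$. This neighbourhood has bounded projection to $Q$, so $x''$ on it is determined near $g_Qo_H$. Suppose an earlier correction, at $H'$, affects a point $v$ of this neighbourhood. By $(*)$, $o_{H'}$ is close to $[v,g_Qv]$, and this geodesic passes close to $o_H$. Since $d(o_{H'},Q)<d(o_H,Q)$, the point $o_{H'}$ is within a uniform distance $J$ of $[o_H,g_Qo_H]$.

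Every chain of dependence therefore gives points $o_0=o_H,o_1,\dots,o_k$ whose distances $d_i$ to $Q$ are strictly decreasing integers, with
\[
d(o_i,o_{i+1})\le d_i-d_{i+1}+2J\le(2J+1)(d_i-d_{i+1}).
\]
Join consecutive points by geodesics, and join $o_k$ to $g_Qo_k$. Along this path the distance to $Q$ decreases at a definite rate, up to a bounded error, so the path is a uniform quasigeodesic. By (G1) it passes close to $g_Qo_0$, and its remaining length is then bounded. So $g_Qo_k$ is uniformly close to $g_Qo_0$.

Hence the label and the correction at $H$ are determined near $g_Qo_H$. If $v\in M_H$, or if the correction affects $v$, then $g_Qo_H$ is close to $g_Qv$. This proves (iii).

\smallskip\noindent\emph{Step 4: assembly.}
Let $\cY_H'\subseteq\cY_H$ be the image of $\cX'$. Apply the induction hypothesis to $\cX'$ and the groups $L_t$. We obtain an equivariant family of finite subspaces $\cZ_t\subseteq\cX'$ such that $\cZ_t\to\cY_H'$ is onto for each edge $H$ at $t$. By separability, there is a finite-index normal subgroup $L'\unlhd L$ such that $L'\cap L_t$ acts trivially on $\cZ_t$ for every $t$. The spaces $\cZ_t$ and $\cY'_H$ then descend to the finite graph $L'\backslash T$.

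Let $m$ be a common multiple of the numbers $|\cZ_t|$. Over each vertex $t$ of this graph, take $m/|\cZ_t|$ copies of each element of $\cZ_t$. At either end of an edge $H$, exactly $m/|\cY'_H|$ of these copies map to any given element of $\cY_H'$. Matching them gives a finite covering graph. Lift $T$ to it so that $H_0$ receives the label $y^*$.

We obtain elements $z_t\in\cZ_t$, equivariant under a finite-index subgroup of $L$, whose labels agree across each edge. Let $x_t\in\cX$ be the first coordinate of $z_t$. If $H$ joins $t$ and $t'$, then $x_t=x_{t'}$ on $N_H$. Let $Q$ be the half-space of $H$ containing $X_{t'}$. Then $\pi_Q(x_{t'}-x_t)$ equals $x_{t'}-x_t$ on $Q$ and vanishes off $Q$.

Orient the edges away from an endpoint $t_0$ of $H_0$, and add all these terms to $x_{t_0}$. The sum is locally finite, so it is an element $x\in\cX$, and $x=x_t$ on each $X_t$. Thus $x$ is periodic. If $H$ separates $v\in\Omega$ from $X_{t_0}$, then $v\in N_H$. Hence $x(v)=x_{t_0}(v)=y^*(v)=x_0(v)$.
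\end{proof}

\subsection{Filling cycles}

\begin{proof}[Proof of Theorem \ref{transfer}]
Let $P$ act freely and cocompactly on $X$. Choose a $1$-cycle $c$ in $P\backslash X$ over $\F_\ell$ with $a(c)\ne0$, and let $\tilde c$ be its full preimage. Put
\[
\cX=\{(t,x): t\in\F_\ell,\ x\text{ a locally finite $2$-chain in }X,\ \partial x=t\tilde c\}.
\]
At each vertex, record $t$ and the coefficients of the squares containing that vertex. We make $\cX$ a system by pushing cycles to infinity, following Bestvina and Mess \cite{BM}.

For convex $Q$ and a vertex $v$, let $S(v,k)=\{w\in X\cup\partial X:(g_Qv\,|\,w)_v\le k\}$, using the Gromov product based at $v$. By cocompactness there is a uniform $k$ such that $S(v,k)$ contains a geodesic ray $\gamma_v$ starting at $v$.

The boundary is connected and locally connected, and it has no cut points \cite{BM,Swa}. By compactness, for each $\epsilon>0$ there is $\epsilon'>0$ such that two points $\epsilon$-far from a boundary point can be joined by a path staying $\epsilon'$-far from it. So for each edge $e$ from $v$ to $v'$, the endpoints of $\gamma_v$ and $\gamma_{v'}$ are joined by a boundary path in $S(v,k')$, with $k'$ uniform. Coning this path to $v$ gives a locally finite $2$-chain $h_Q(e)$ in $S(v,k'')$, with $k''$ uniform and
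\[
\partial h_Q(e)=e+\gamma_{v'}-\gamma_v.
\]
Since $P$ acts freely, all choices can be made equivariantly in $(Q,v)$ and $(Q,e)$.

Take $R_1$ large. If $d(v,Q)>R_1$ and $w\in S(v,k'')$, then $d(w,Q)>2$, the gate $g_Qw$ is within $K$ of $g_Qv$, and $[w,g_Qw]$ passes close to $v$. Hence, for a locally finite $1$-cycle $u$ supported more than $R_1$ from $Q$, the chain $h_Q(u)$ is locally finite, has boundary $u$, and vanishes on the squares meeting $Q$.

Let $x_Q$ be the restriction of $x$ to the squares meeting the $R_1$-neighbourhood of $Q$. Define
\[
\pi_Q(t,x)=\bigl(t,\ x_Q+h_Q(t\tilde c-\partial x_Q)\bigr).
\]
Conditions (i) and (ii) are clear. The coefficient of an edge in $t\tilde c-\partial x_Q$ depends on $x$ only if that edge is within $R_1+2$ of $Q$, and this gives (iii). Also $(1,h_{\{o\}}(\tilde c))\in\cX$ for any vertex $o$.

Pass to a finite-index subgroup as in Theorem \ref{known}(1). Proposition \ref{periodic} gives $(1,x)\in\cX$ fixed by a finite-index subgroup $P'\le P$. So the transfer of $c$ vanishes in $H_1(P';\F_\ell)$. Every corestriction from $P'$ therefore vanishes on $c$, while $a$ does not.
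\end{proof}

\section{Wall quotients and cup products}\label{s:cup}

From now on, $\Gamma$ is a rigid hyperbolic group acting properly and cocompactly on $X$. We assume that the action is essential, as we may by \cite{CS}.

\subsection{Sparse hyperplanes}
The next lemma uses a detour argument of the kind found in \cite{MS}.

\begin{lemma}\label{detour}
There is $R_0\ge K$ with the following property. Let $D$ be convex, let $\hs_1,\hs_2,\dots$ be half-spaces, and suppose that any two of these sets are more than $R_0$ apart. Then any two points of $\partial D$ lie in a connected subset of $\partial(X\setminus\bigcup_j\hs_j)$.
\end{lemma}
\begin{proof}
Use a visual metric with parameter $\epsilon$, based at a point $o\in D$. By \cite[proof of Corollary 1.2]{Mac}, $\partial X$ is annularly linearly connected. In particular there is $\lambda\ge1$ such that two points at distance $s$ from a point $\eta$ can be joined by a path whose distance from $\eta$ stays in $[s/\lambda,2\lambda s]$. By cocompactness, all constants are independent of $o$.

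Order the half-spaces so that $d_j=d(o,\hs_j)$ is non-decreasing, and put $r_j=e^{-\epsilon d_j}$. Then $\operatorname{diam}\partial\hs_j\le\kappa r_j$ for a uniform $\kappa$. At time $d_j$, a ray from $o$ to $\partial\hs_j$ is uniformly close to $\hs_j$. At the same time, a ray to $\partial D$, or to $\partial\hs_i$ with $i<j$, is uniformly close to $D$ or $\hs_i$. So if $R_0$ is large, $\partial\hs_j$ is more than $4\lambda^2\kappa r_j$ from $\partial D$ and from every such $\partial\hs_i$.

Start with any path joining the two given points. At stage $j$, pick $\eta\in\partial\hs_j$ if there is one, and put $s=2\lambda\kappa r_j$. Replace the part of the path between its first and last visits to $\ol B(\eta,s)$ by a path as above. The new path avoids $\partial\hs_1,\dots,\partial\hs_j$, so it lies in the boundary of $X\setminus(\hs_1\cup\dots\cup\hs_j)$. These convex sets decrease and contain $o$. A Hausdorff limit of the paths is therefore a continuum in the boundary of their intersection.
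\end{proof}

A family of hyperplanes is \emph{sparse} if its members are pairwise more than $R_0$ apart. Fix a finite-index normal subgroup $\Gamma_1\unlhd\Gamma$, acting freely and specially, whose orbits of hyperplanes are sparse. By (G2), a non-trivial element of $\Gamma_1$ preserves at most one member of a sparse family.

\begin{definition}
A \emph{wall quotient} is an epimorphism $q\colon\Gamma'\to F$ from a finite-index subgroup of $\Gamma_1$ to a free group, which kills the vertex stabilizers of the tree dual to some $\Gamma'$-invariant sparse family.
\end{definition}

Wall quotients remain wall quotients after restriction to a finite-index subgroup, and after composition with an epimorphism to a free group.

\subsection{Cup products of large rank}

\begin{proposition}\label{cup}
Let $q\colon\Gamma'\to F$ be a wall quotient with kernel $N$. Let $a\colon\Gamma'\to\F_\ell$ be a homomorphism that is non-trivial on $N$. There are a finite-index subgroup $\Gamma''\le\Gamma'$ and a finite $\F_\ell\Gamma''$-module $W$ such that, for every finite $\F_\ell[q(\Gamma'')]$-module $V$, the map
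\[
a\cup{}\colon H^1(\Gamma'';W\otimes V)\to H^2(\Gamma'';W\otimes V)
\]
has rank at least $\dim V$.
\end{proposition}
\begin{proof}
Let $T$ be the dual tree, and choose $c\in N$ with $a(c)\ne0$. Since $N$ contains the vertex stabilizers, $N\backslash T$ is locally finite. Project a path from a vertex $v$ to $cv$ to a finite subgraph $\cG_0\subseteq N\backslash T$. Let $\cG_1$ and $\cG_2$ be its $1$- and $2$-neighbourhoods.

Let $T_i$ be the component of the preimage of $\cG_i$ containing $v$, and let $\Pi_i$ be its stabilizer in $N$. Then $c\in\Pi_0\le\Pi_1\le\Pi_2$. The group $\Pi_i$ acts cocompactly on the convex set $X_i\subseteq X$ lying over $T_i$. A \emph{boundary edge} of $T_i$ is an edge with exactly one endpoint in $T_i$.

No boundary edge of $T_1$ touches $T_0$. So Lemma \ref{detour} applies to $X_0$ and the half-spaces complementary to $X_1$. The two fixed points of $c$ thus lie in one connected component of $\partial\Pi_1$. This component is the boundary of a one-ended free factor $P_1$ of $\Pi_1$, and $P_1$ is its stabilizer. Hence $c\in P_1$.

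The stabilizers in $\Pi_2$ of the boundary edges of $T_2$ form a malnormal family of quasiconvex subgroups. They meet $\Pi_1$ trivially, since an element of the intersection fixes a path of length at least two. Let $\Pi_2\to\Theta$ be the filling given by Theorem \ref{known}(4).

The closure of $\langle c\rangle$ in $\wh\Theta$ is $\wh\Z$, and $\Theta$ has finitely many conjugacy classes of torsion elements. By compactness, $c$ lies in a torsion-free finite-index subgroup $\Theta'\le\Theta$. Let $\Pi\le\Pi_2$ be its preimage. The stabilizers in $\Pi$ of the boundary edges of $T_2$ have finite, and hence trivial, images in $\Theta'$.

The group $P=P_1\cap\Pi$ is one-ended, contains $c$, and embeds as a quasiconvex subgroup of $\Theta'$. By Theorem \ref{transfer} and separability, there is a finite quotient $\Pi\to\Theta'\to Q$ such that $a|_P$ is not a corestriction from $P'=\ker(P\to Q)$. Consider the augmentation sequence
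\[
0\to W\to\F_\ell Q\to\F_\ell\to0,
\]
with extension class $e\in H^1(\Pi;W)$. This class vanishes on the stabilizers of the boundary edges of $T_2$. If $a\cup e=0$, then $a$ lifts to $H^1(\Pi;\F_\ell Q)$. As a $P$-module, $\F_\ell Q$ is a sum of copies of $\F_\ell[P/P']$. So Shapiro's lemma would make $a|_P$ a corestriction from $P'$. Therefore $a\cup e\ne0$.

By separability, there is a finite-index subgroup $\Gamma''\le\Gamma'$ containing $\Pi$ such that $\Pi\backslash X_2$ embeds in $\Gamma''\backslash X$ and $\Pi\to Q$ extends to $\Gamma''$. Collapse the $\Gamma''$-translates of $T_2$ to points. In the resulting splitting of $\Gamma''$, the group $\Pi$ is a vertex group, and $e$ vanishes on the incident edge groups.

Now $\Pi\le N$ acts trivially on $V$. By the Mayer--Vietoris sequence, each class $e\otimes y$ with $y\in V$ extends to $\Gamma''$. The cup product of the extension with $a$ restricts to $(a\cup e)\otimes y$ on $\Pi$. This gives the rank bound.
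\end{proof}

\section{Kernels of wall quotients}\label{s:ker}

For the rest of the paper, let $G=\wh\Gamma$, and let $\Delta\le G$ be a finitely generated subgroup such that $\wh\Delta\to G$ is an isomorphism. For a finite-index subgroup $\Gamma'\le\Gamma$, write $G'$ for its closure and $\Delta'=\Delta\cap G'$. We use the same convention for other decorations. Thus $\wh{\Delta'}=G'$.

\begin{theorem}\label{kernel}
Let $q\colon\Gamma'\to F$ be a wall quotient, and let $J$ be any quotient group of $F$. Then $\Delta'$ meets the kernel of $G'\to\wh J$ in a dense subgroup. Equivalently, the image $\Delta_J$ of $\Delta'$ in $\wh J$ has profinite completion $\wh J$.
\end{theorem}

\subsection{Approximation}
Let $L$ be a group with a chain of normal subgroups that has trivial intersection and finitely generated torsion-free nilpotent quotients $L_k$. Then $L$ is bi-orderable. Let $\cD=\F_\ell(\!(L)\!)$ be its division ring of Malcev--Neumann series, and let $\cD_k$ be the Ore division ring of $\F_\ell L_k$. We use two approximation theorems for finite matrices.
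\begin{enumerate}[label=(A\arabic*),leftmargin=*]
\item The rank over $\cD_k$ of a matrix over $\F_\ell L$ is at most its rank over $\cD$, with equality for large $k$ \cite{EL}, \cite[Theorem 1.2 and Corollary 1.3]{JZ}.
\item Let $Q_j$ be the finite quotients of $L_k$ given by a residual chain. For a matrix over $\F_\ell L_k$, the $\F_\ell$-rank of its action on $\F_\ell Q_j$, divided by $|Q_j|$, converges to its rank over $\cD_k$ \cite{LLS}.
\end{enumerate}
Both statements extend to linear systems with finitely many unknowns and infinitely many equations. For (A1), some finite subsystem has the full rank over $\cD$. For (A2), the ring $\F_\ell L_k$ is Noetherian.

Fix a prime $p$. For a wall quotient $q\colon\Gamma'\to F$, let $M(q)$ be the kernel of the map from $\Delta'$ to the pro-$p$ completion $F_{(p)}$.

\begin{lemma}\label{half}
The closure of $M(q)$ in $G'$ contains $N=\ker q$.
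\end{lemma}
\begin{proof}
Otherwise some finite quotient of $G'$ kills $M(q)$ but not $N$. Let $U$ be the preimage of a subgroup of prime order $\ell$ in the image of $N$. We obtain $a\colon U\to\F_\ell$ that kills $M(q)$ but not $N\cap U$. Apply Proposition \ref{cup} to $\Gamma\cap U$, obtaining $\Gamma''$ and $W$.

Let $V_a$ be the module $\F_\ell^2$ on which $g$ acts by $\left(\begin{smallmatrix}1&a(g)\\0&1\end{smallmatrix}\right)$. For a finite module $V$, the rank of $a\cup{}$ on $H^1(\Gamma'';W\otimes V)$ equals
\begin{equation}\label{defect}
2\dim Z^1(W\otimes V)-\dim Z^1(W\otimes V_a\otimes V).
\end{equation}
These spaces of cocycles are the same for $\Gamma''$, $G''$ and $\Delta''$. We compute them using $\Delta''$.

Let $L$ be the image of $\Delta''$ in $F_{(p)}$. Let $L_k$ be its images modulo the lower central series of $F_{(p)}$; they are torsion-free nilpotent. Since $a$ kills $M(q)$, it factors through $L$. Define $\partial\colon\cD\to\cD$ by $\partial(\sum c_gg)=\sum a(g)c_gg$. Then $y\mapsto(\partial y,y)$ is a $\Delta''$-equivariant section of $V_a\otimes\cD\to\cD$. So every cocycle with values in $W\otimes\cD$ lifts, and
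\[
\dim_\cD Z^1(\Delta'';W\otimes V_a\otimes\cD)=2\dim_\cD Z^1(\Delta'';W\otimes\cD).
\]

Both spaces are solution sets of linear systems over $\F_\ell L$ in finitely many unknowns. By (A1), the same equality holds over $\cD_k$ for large $k$. Take finite quotients $Q_j$ of $L_k$ coming from a basis of open normal subgroups in the corresponding quotient of $F_{(p)}$. By (A2), the number \eqref{defect} for $V=\F_\ell Q_j$ is $o(|Q_j|)$.

But $Q_j$ is a quotient of $q(\Gamma'')$, so Proposition \ref{cup} says that this number is at least $|Q_j|$. This is a contradiction.
\end{proof}

\subsection{Counting representations}

\begin{proof}[Proof of Theorem \ref{kernel}]
First let $J=F$, of rank $n$. By Lemma \ref{half}, it suffices to prove that $M(q)$ has trivial image in $\wh F$. So it suffices to show that it acts trivially in each representation $V\colon F\to\GL_d(\F_p)$.

Let $q''$ be the restriction of $q$ to the preimage of $\ker V$. Then $M(q'')$ is normal in $\Delta'$. Consider the affine $\F_p$-scheme of finite type
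\[
Z=\Hom(\Delta'/M(q''),\GL_d).
\]
A point of $Z$ over a finite ring extends continuously to $G'$. It kills $N$, by Lemma \ref{half} applied to $q''$, so it is a representation of $F$. Hence
\[
|Z(\F_{p^r})|\le|\GL_d(\F_{p^r})|^n\le p^{rnd^2}.
\]

Conversely, any deformation of $V$ or of the trivial representation of $F$, over a finite local $\F_p$-algebra, maps $\ker V$ to a $p$-group. It therefore defines a point of $Z$. So $Z$ is smooth of dimension $nd^2$ at both $V$ and the trivial representation. By the Lang--Weil estimate, these two points lie on the same geometrically irreducible component.

Deformations of the trivial representation factor through $F_{(p)}$. So $M(q)$ acts trivially on a formal neighbourhood of a smooth point of this component, and hence on all of it. In particular it acts trivially in $V$.

Now let $J=F/B$. Let $b\in q^{-1}(B)$ with $q(b)\ne1$. By Marshall Hall's theorem, $q(b)$ belongs to a basis of a finite-index subgroup $F'\le F$. The map $q^{-1}(F')\to F'/\langle\!\langle q(b)\rangle\!\rangle$ is a wall quotient. Its kernel contains $b$ and lies in $q^{-1}(B)$. By the first case, $b$ is a limit of elements of $\Delta'\cap\ol{q^{-1}(B)}$. The same holds for $b\in N$, and the theorem follows.
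\end{proof}

\section{Integrality}\label{s:int}

\begin{proposition}\label{free}
Let $\Gamma'\to F^+$ be a wall quotient. Let $F^+\to F$ be a non-injective epimorphism to a free group of rank $n\ge2$. Then $\Delta_F$ is free.
\end{proposition}
\begin{proof}
Choose a basis $x_1,\dots,x_n$ of $F$ and distinct primes $p_0,\dots,p_n>3$. Choose $\rho\colon F\to\SL_2(\Z)$ that is trivial modulo $3$, is surjective modulo $p_0$, and satisfies
\[
\rho(x_i)\equiv(-1)^{\delta_{ij}}I\pmod{p_j}\qquad(1\le i,j\le n).
\]
Then $\rho$ is absolutely irreducible. For each prime $p$, it extends to $\wh F\to\SL_2(\Z_p)$. Let $\rho_p$ be the restriction of this extension to $\Delta_F$.

Let $\Lambda\le\Z^2$ be the $F$-submodule generated by a non-zero vector, and put $J=\Lambda\rtimes F$. The map $F^+\to F$ kills at least one element of a suitable basis and sends the remaining ones to $x_1,\dots,x_n$ or to $1$. So it lifts to an epimorphism $F^+\to J$. By Theorem \ref{kernel}, $\wh{\Delta_J}=\wh J$ and $\wh{\Delta_F}=\wh F$.

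For a two-dimensional representation $\sigma$ of $F$ over $\Q_p$, we have
\[
\dim Z^1(J;\sigma)=2n+\dim\Hom_F(\Lambda,\sigma).
\]
This exceeds $2n$ exactly when $\sigma\cong\rho\otimes\Q_p$. If $\sigma$ takes values in $\GL_2(\Z_p)$, then it extends to $\wh F$, and $J$ and $\Delta_J$ have the same space of cocycles.

Let $\Sigma$ be the set of representations $\sigma\colon\Delta_F\to\GL_2(\C)$ with $\dim Z^1(\Delta_J;\sigma)>2n$. It contains each $\rho_p$, under any embedding $\Q_p\to\C$. Given two members of $\Sigma$, their matrix entries generate a finitely generated ring. By Cassels' theorem \cite{Cas}, this ring embeds in $\Z_p$ for some $p$. Both members then become conjugate to $\rho_p$.

So all members of $\Sigma$ have the same character $\chi$. Since $\Sigma$ is invariant under $\mathrm{Aut}(\C)$, the character $\chi$ is rational. It is the character of every $\rho_p$, so it takes values in $\Z$.

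The absolutely irreducible representations $\rho_p$ therefore have a common kernel. Their common image $\Xi$ spans an order in a quaternion algebra over $\Q$. This algebra splits at every finite prime, so it is $M_2(\Q)$. Hence $\Xi$ embeds in $\SL_2(\Z)$.

Since $\rho_3$ is trivial modulo $3$, the group $\Xi$ is torsion-free, and so it is free. Reducing $\rho_{p_1},\dots,\rho_{p_n}$ modulo their primes maps $\Xi$ onto $\{\pm1\}^n$. So $\Xi$ has rank at least $n$. The epimorphism $\wh F=\wh{\Delta_F}\to\wh\Xi$ is thus an isomorphism, because finitely generated profinite groups are Hopfian. Hence $\Delta_F\cong\Xi$.
\end{proof}

\section{Actions on profinite trees}\label{s:tree}

\subsection{Hyperplane trees}\label{setup}
Let a finite-index subgroup of $\Gamma_1$ act on the tree dual to one of its orbits of hyperplanes. The action is minimal, since $X$ is essential. Edge stabilizers are infinite, since $\Gamma$ is one-ended, and distinct edge stabilizers intersect trivially. So every vertex has infinite valence. By separability, the quotient graph of any sufficiently deep finite-index normal subgroup has first Betti number at least two.

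Fix a finite-index subgroup $\Gamma_0\le\Gamma_1$, normal in $\Gamma$, such that $b_1(\Gamma_0\backslash T^+)\ge2$ for each tree $T^+$ dual to a $\Gamma_1$-orbit. Let $S$ be the set of $\Gamma_0$-orbits of hyperplanes, and let $T_s$ be the tree dual to $s\in S$. Take a cofinal chain $(\Gamma_n)_{n\ge2}$ of finite-index normal subgroups of $\Gamma_0$, with $b_1(\Gamma_n\backslash T_s)\ge2$ for all $n$ and $s$.

The group $G_0$ acts on the profinite tree $\wh T_s=\varprojlim\Gamma_n\backslash T_s$ without a global fixed vertex. By Theorem \ref{known}(2),
\begin{equation}\label{acyl}
\text{a non-trivial element of $G_0$ fixes at most one edge of }\wh T_s.
\end{equation}

Let $N_{s,n}$ be generated by the vertex stabilizers of $\Gamma_n$ in $T_s$, and put $E_{s,n}=\Gamma_0/N_{s,n}$. This virtually free group acts on the tree $T_{s,n}=N_{s,n}\backslash T_s$ with finite stabilizers. Let $\wh T_{s,n}$ be the corresponding profinite Bass--Serre tree, so that $\wh T_s=\varprojlim\wh T_{s,n}$. Let $\Delta_{s,n}$ be the image of $\Delta_0$ in $\wh E_{s,n}$.

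\begin{lemma}\label{vfree}
The group $\Delta_{s,n}$ is virtually free, with profinite completion $\wh E_{s,n}$.
\end{lemma}
\begin{proof}
The statement about the completion follows from Theorem \ref{kernel}. Let $T^+$ be dual to the $\Gamma_1$-orbit containing $s$. Collapsing edges gives an epimorphism of wall quotients
\[
F^+=\pi_1(\Gamma_n\backslash T^+)\to F=\pi_1(\Gamma_n\backslash T_s).
\]
The graph $\Gamma_0\backslash T_s$ has one edge, while $b_1(\Gamma_0\backslash T^+)\ge2$. So some element of $\Gamma_0$ is elliptic in $T_s$ but survives in $\pi_1(\Gamma_0\backslash T^+)$. A power of it survives in $F^+$ and dies in $F$. By Proposition \ref{free}, the finite-index subgroup $\Delta_F\le\Delta_{s,n}$ is free.
\end{proof}

By \cite{HW}, $\Gamma_0$ is a virtual retract of a right-angled Artin group $A$ with generating set $S$. There is also an equivariant embedding of the $1$-skeleton of $X$ into the Cayley graph of $A$, which sends edges dual to $s$ to edges labelled $s$.

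For $I\subseteq S$, let $\wh A_I$ be the closed subgroup of $\wh A$ generated by $I$. It is the image of the retraction $r_I$ that kills $S\setminus I$. Let $U_s$ be the profinite Bass--Serre tree whose vertices are the cosets of $\wh A_{S\setminus s}$ and whose edges are the cosets of $\wh A_{\lk s}$. The edge $g\wh A_{\lk s}$ joins the vertices containing $g$ and $gs$. The embedding induces $G_0$-equivariant maps $\wh T_s\to U_s$.

\begin{lemma}\label{small}
Each non-trivial $\delta\in\Delta_0$ has infinite order in some $\Delta_{s,n}$. Each non-cyclic subgroup of $\Delta_0$ contains a non-abelian free group and has trivial centralizer in $G_0$.
\end{lemma}
\begin{proof}
Suppose $\delta$ has finite order in every $\Delta_{s,n}$. By compactness it fixes a vertex of each $\wh T_s$, so it is conjugate into each $\wh A_{S\setminus s}$. If an element of $\wh A_I$ is conjugate into $\wh A_{S\setminus s}$, applying $r_I$ shows that it is conjugate into $\wh A_{I\setminus s}$. By induction, $\delta=1$.

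Now let $1\ne\delta\in L\le\Delta_0$. Choose $s$ and $n_0$ such that $\delta$ has infinite order in $\Delta_{s,n_0}$. Then $\delta$ fixes no vertex of $\wh T_s$.

Suppose $B\le G_0$ is normalized by $\delta$ and has finite image in every $\wh E_{s,n}$. We claim that $B=1$. Its fixed set in $\wh T_s$ is non-empty and $\delta$-invariant. If $B\ne1$, this set is a vertex or an edge by \eqref{acyl}. Then $\delta$ fixes a vertex, which is false.

If all the images of $L$ in the groups $\Delta_{s,n}$ are virtually cyclic, the claim applies to $B=\ker(L\to\Delta_{s,n_0})$. So $L$ is virtually cyclic and torsion-free, and hence cyclic. Otherwise, by Lemma \ref{vfree}, these images contain non-abelian free groups for large $n$, and so does $L$. Two non-commuting elements of a free group have trivial common centralizer in its completion, by Theorem \ref{known}(2,3). So the centralizer of $L$ has finite image in each $\wh E_{s,n}$, and it is trivial by the claim.
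\end{proof}

\subsection{An invariant component}

\begin{proposition}\label{component}
Suppose that $\Delta_0$ does not split over a trivial or infinite cyclic subgroup. Then $\Delta_0$ preserves a component of each $\wh T_s$.
\end{proposition}
\begin{proof}
We drop $s$ from the notation. Fix a finite generating set of $\Delta_0$. Let $d_m$ be the minimum, over the vertices of the finite graph $\cG_m=\Gamma_m\backslash T$, of the largest displacement by a generator. The sequence $d_m$ is non-decreasing. If it is bounded, compactness gives a vertex of $\wh T$ moved a finite distance by each generator, and we are done. So assume $d_m\to\infty$.

Fix $h\ne1$ in the stabilizer $\Gamma_e\le\Gamma_0$ of an edge of $T$. Exhaust $\Delta_0\setminus\{1\}$ by increasing finite sets $\Omega_m$. Given $m$, use \eqref{acyl} and compactness to choose $n\ge m$ with the following property. For each $g\in\Omega_m\cup\{h\}$, all edges of $\wh T_n$ fixed by $g$ have the same image in $\cG_m$. The same then holds for every $G_0$-conjugate of $h$.

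Let $Y$ be a minimal Bass--Serre tree, with finite stabilizers, for the virtually free group $\Delta_{s,n}$. We claim that each edge stabilizer $B$ of $Y$ contains an $\wh E_n$-conjugate of the image of $\Gamma_e$.

Suppose not, and collapse all the other edge orbits. By Lemma \ref{vfree}, $\wh E_n$ acts on the resulting profinite Bass--Serre tree, without a global fixed vertex and with edge stabilizers conjugate to $B$. Each vertex or edge stabilizer of $E_n$ on $T_n$ is finite and contains a conjugate of the image of $\Gamma_e$. So it fixes exactly one vertex of this profinite tree. As $T_n$ is connected, this is always the same vertex, and it is fixed by $E_n$. This contradiction proves the claim.

Choose an equivariant map $f$ from the vertices of $Y$ to those of $\wh T_n$. Collapse each edge of $Y$ whose endpoints have the same image. For each remaining edge $[y,y']$, the subtree $[fy,fy']$ is fixed by a conjugate of $h$. So all its edges map to one edge of $\cG_m$, which we call the \emph{colour} of $[y,y']$. The images of $fy$ and $fy'$ in $\cG_m$ are endpoints of this edge. All edges of $Y$ fixed by a given element of $\Omega_m$ have the same colour.

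Let $Y_m$ be the bipartite tree whose vertices are the vertices of $Y$ and the maximal monochromatic subtrees of $Y$, with adjacency given by inclusion. An element fixing a path of length five in $Y_m$ fixes edges of $Y$ of two different colours. So each element of $\Omega_m$ has a fixed set of diameter at most four. Two vertices of $Y$ at distance $2k$ in $Y_m$ have images at distance at most $k$ in $\cG_m$. So the minimal displacement of the generators on $Y_m$ tends to infinity.

Rescale by this displacement and pass to a limit. We obtain an action of $\Delta_0$ on an $\mathbb R$-tree without a global fixed point. Two elements fixing an arc act as short translations on a long segment of $Y_m$. Their commutator then fixes a long segment, so it is trivial. Thus arc stabilizers are abelian.

Call a group \emph{small} if it has no non-abelian free subgroup. Guirardel \cite[\S5]{Gui} proved the following: if a finitely generated group has only finitely generated small subgroups, and acts non-trivially on an $\mathbb R$-tree with small arc stabilizers, then it splits over a small subgroup. By Lemma \ref{small}, the small subgroups of $\Delta_0$ are cyclic. This contradicts the hypothesis.
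\end{proof}

\section{Realization}\label{s:real}

In this section we combine the invariant components of the different trees.

\begin{proposition}\label{realize}
If $\Delta_0$ does not split over a trivial or infinite cyclic subgroup, then $\Delta$ is conjugate in $G$ to a subgroup of $\Gamma$.
\end{proposition}

\subsection{Standard cosets}
A \emph{standard coset} is a set $Z=g\wh A_I$. Let $U_s(Z)$ consist of the vertices of $U_s$ meeting $Z$ and, if $s\in I$, the edges meeting $Z$. It is a subtree, being the closure of the image of a Cayley graph of $A_I$.

Finitely many standard cosets that meet pairwise have a common point. Indeed, a non-empty intersection of two standard cosets is standard, so it suffices to treat three. After translation, two of them are $\wh A_I$ and $\wh A_J$, and the third contains points $a\in\wh A_I$ and $b\in\wh A_J$. Applying $r_I$ to $a^{-1}b$ shows that $r_I(b)$ lies in all three.

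\begin{lemma}\label{align}
For each $s\in S$, let $K_s$ be a connected subgraph of a component of $U_s$. Suppose that, for all $s$ and $t$, each vertex of $K_s$ meets some vertex of $K_t$ as a coset. Suppose also that a standard coset $Z$ meets a vertex of each $K_t$. Then some point of $Z$ lies in a vertex of every $K_t$.
\end{lemma}
\begin{proof}
Choose a vertex $v$ of $K_s$ meeting $Z$. For each $t$, the subtrees $U_t(Z)$ and $U_t(v)$ intersect each other, and both meet $K_t$. Their union is a subtree, so it contains a finite path in $K_t$ from one to the other. Some vertex $w$ of this path belongs to both subtrees. The cosets $Z$, $v$ and $w$ meet pairwise, so $Z\cap v$ meets $w$.

Thus $Z\cap v$ satisfies the hypothesis on $Z$. Repeat this for each $s\in S$ in turn.
\end{proof}

For $g,g'\in\wh A$, let $d_s(g,g')\in\mathbb N\cup\{\infty\}$ be the distance in the abstract graph $U_s$ between the vertices containing them. Put $D(g,g')=\sum_sd_s(g,g')$.

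\begin{lemma}\label{finite}
If $D(g,g')$ is finite, then $g^{-1}g'\in A$.
\end{lemma}
\begin{proof}
We induct on $D(g,g')$. If it is zero, then $g^{-1}g'\in\bigcap_s\wh A_{S\setminus s}=1$.

Otherwise, let $K_s$ be the finite geodesic in $U_s$ between the vertices containing $g$ and $g'$. For $t\ne s$, consider the subtrees $U_t(w)$ as $w$ ranges over the vertices of $K_s$. Consecutive ones intersect, because $b$ and $bs$ always lie in the same vertex of $U_t$. Their union is therefore a subtree containing both endpoints of $K_t$, so it contains $K_t$. Hence every vertex and every edge of $K_t$, viewed as a coset, meets a vertex of $K_s$.

Apply Lemma \ref{align} to an edge $Z$ of some $K_t$. We obtain $b\in Z$ lying in a vertex of each $K_s$. The points $b$ and $bt$ lie in the two endpoints of $Z$, and in the same vertex of $U_s$ for $s\ne t$. Naming them $b_1,b_2$ in a suitable order gives
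\[
D(g,b_1)+1+D(b_2,g')=D(g,g').
\]
By induction, $g^{-1}b_1$ and $b_2^{-1}g'$ lie in $A$. So does $b_1^{-1}b_2=t^{\pm1}$.
\end{proof}

\subsection{Conjugating into $\Gamma$}

\begin{proof}[Proof of Proposition \ref{realize}]
By Proposition \ref{component}, $\Delta_0$ preserves a component of $\wh T_s$. It fixes no vertex there, since it is dense in $G_0$. Its minimal subtree has non-trivial edge stabilizers, since $\Delta_0$ does not split over the trivial group. So the vertices of this component with non-trivial stabilizer in $\Delta_0$ span a $\Delta_0$-invariant subtree $K_s'$. Let $K_s$ be its image in $U_s$. We check the hypothesis of Lemma \ref{align}.

Let $v$ be a vertex of $K'_s$, fixed by $1\ne\delta\in\Delta_0$, and let $t\ne s$. The preimage of $v$ in $\wh X=\varprojlim\Gamma_n\backslash X$ is a translate of the closure of a convex region of $X$. It projects onto a $\delta$-invariant subtree $Y\subseteq\wh T_t$. The coset of $\wh A$ corresponding to $v$ meets the coset corresponding to each vertex of $Y$. So it suffices to show that $Y$ meets $K'_t$.

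Take a finite path $\alpha=[w,\delta w]$ in $K'_t$. The set $Y'=\ol{\langle\delta\rangle}\cdot\alpha$ is another $\delta$-invariant subtree. Suppose first that $\delta$ fixes no vertex of $\wh T_t$. Then $Y$ and $Y'$ both contain its unique minimal invariant subtree, and by invariance $Y$ meets $\alpha$.

Suppose instead that $\delta$ fixes a vertex. Then $Y$ and $Y'$ each contain a fixed vertex, and the one in $Y'$ lies on $\alpha$. By \eqref{acyl}, the whole fixed set is a vertex or an edge, so it lies in $K_t'$. In both cases $Y$ meets $K'_t$.

Lemma \ref{align}, with $Z=\wh A$, now gives $u\in\wh A$ lying in a vertex of every $K_s$. Each $K_s$ is $\Delta_0$-invariant, so $D(u,\delta u)$ is finite for all $\delta\in\Delta_0$. By Lemma \ref{finite}, $u^{-1}\Delta_0u\le A$.

Let $r\colon A'\to\Gamma_0$ be a retraction from a finite-index subgroup of $A$. Since $\wh A=\wh{A'}A$, we may multiply $u$ on the right by an element of $A$ and assume that $u\in\wh{A'}$. Then $u^{-1}\Delta_0u\le A\cap\wh{A'}=A'$. Applying $\wh r$ gives $\wh r(u)^{-1}\Delta_0\,\wh r(u)\le\Gamma_0$.

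After conjugating $\Delta$, we therefore have $\Delta_0\le\Gamma_0$. Every element of $\Delta$ normalizes the non-cyclic group $\Delta_0$, so it lies in $\Gamma$ by Lemma \ref{conj}.
\end{proof}

\section{Finishing the proof}\label{s:end}

\subsection{Outer automorphisms}

\begin{proposition}\label{out}
For every rigid cubulated hyperbolic group $\Gamma$, the map $\Out(\Gamma)\to\Out(\wh\Gamma)$ is an isomorphism. In particular, $\Out(\wh\Gamma)$ is finite.
\end{proposition}
\begin{proof}
By Lemma \ref{conj}, the normalizer of $\Gamma$ in $\wh\Gamma$ is $\Gamma$. This gives injectivity.

Let $\phi$ be an automorphism of $\wh\Gamma$. The groups $\phi(\Gamma)$ and $\phi^{-1}(\Gamma)$ are rigid, so Proposition \ref{realize} applies to both. After composing $\phi$ with an inner automorphism, we have
\[
\Gamma\le\phi^{-1}(\Gamma)\le g\Gamma g^{-1}
\]
for some $g\in\wh\Gamma$. By Lemma \ref{conj}, $g\in\Gamma$. Hence $\phi(\Gamma)=\Gamma$, which gives surjectivity. Finally, $\Out(\Gamma)$ is finite by \cite{Pau,BF}.
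\end{proof}

\subsection{Cyclic splittings}

\begin{lemma}\label{nosplit}
No finite-index subgroup of $\Delta_0$ splits over a trivial or infinite cyclic subgroup.
\end{lemma}
\begin{proof}
Suppose that $\Delta'$ does. We first arrange that the vertex groups are non-cyclic.

If the edge group is trivial, then $\Delta'$ is a non-trivial free product. By the Kurosh theorem, a finite-index subgroup is a free product of two non-cyclic groups.

Suppose the edge group is infinite cyclic. If all vertex groups were cyclic, any finitely many vertex stabilizers would centralize a non-trivial element. By Lemma \ref{small}, they would generate a cyclic group. Then $\Delta'$ would be metabelian, and hence cyclic by the same lemma, which is absurd.

The only remaining case with a cyclic vertex group is $\Delta'=B*_{\langle z^k\rangle}\langle z\rangle$ with $B$ non-cyclic. By Lemmas \ref{vfree} and \ref{small}, some finite-index normal subgroup meets $\langle z\rangle$ inside $\langle z^k\rangle$. In its splitting, each cyclic vertex group equals the incident edge groups, so these vertices can be collapsed away. We then collapse all edges but one.

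We may thus assume that $\Delta'=B_1*_CB_2$ or $\Delta'=B_1*_C$, with non-cyclic vertex groups, and with $C\cong\Z$ in the second case. Choose $c\ne1$ in $C$, or in $B_1$ if $C$ is trivial. Let $\tau$ be the automorphism that fixes $B_1$ pointwise and either conjugates $B_2$ by $c$ or multiplies the stable letter by $c$.

The group $G'=\wh{\Delta'}$ is the completion of a finite-index subgroup of $\Gamma$, and that subgroup is rigid and cubulated. By Proposition \ref{out}, some power $\tau^k$ with $k>0$ is conjugation by an element $g\in G'$. This element centralizes $B_1$, so $g=1$ by Lemma \ref{small}. Thus $\tau^k$ is the identity. It follows that $c^k$ centralizes $B_2$ in the first case, and that $c^k=1$ in the second. Both contradict Lemma \ref{small}.
\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem \ref{C} and Corollary \ref{D}]
Identify $\Delta$ with $\Phi(\Delta)$. Lemma \ref{nosplit} verifies the hypothesis of Proposition \ref{realize}, which proves Theorem \ref{C}. If $\Gamma$ is LERF, the finitely generated subgroup $g\Phi(\Delta)g^{-1}$ of $\Gamma$ is both closed and dense in the profinite topology. So it equals $\Gamma$.
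\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Let $\Delta$ be a cubulated hyperbolic group, and identify $\wh\Delta$ with $\wh\Gamma$ by the given isomorphism. The group $\Delta$ is non-elementary. A splitting of a finite-index subgroup over a virtually cyclic group would induce a splitting excluded by Lemma \ref{nosplit}. So $\Delta$ is rigid.

Apply Theorem \ref{C} in both directions. After a conjugation, we have $\Delta\le\Gamma\le g\Delta g^{-1}$ for some $g\in\wh\Gamma$. Lemma \ref{conj}, applied to $\Delta$, gives $g\in\Delta$. Hence $\Delta=\Gamma$, and the isomorphism is genuine. The statement about outer automorphisms is Proposition \ref{out}.
\end{proof}

\end{document}
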